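\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\id}{id}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}

\begin{document}

\title{Parabolic isometries of cocompact CAT(0)-spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which closed, cocompact groups of isometries of a proper $\CAT(0)$-space contain a parabolic element. This happens if and only if the identity component leaves no flat invariant, and then the identity component contains a parabolic element of translation length zero. In particular, a totally disconnected group of this kind has only semi-simple elements. Geodesics are not assumed to be extendable, and fixed points at infinity are allowed.
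\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A symmetric space of non-compact type has many parabolic isometries, while a locally finite Euclidean building has none. Both are proper $\CAT(0)$-spaces with cocompact isometry group. It is natural to ask which spaces of this class admit a parabolic isometry.

A discrete cocompact group contains no parabolic element (II.6.10 in \cite{BH}). Neither does the automorphism group of a $\CAT(0)$ polyhedral complex with finitely many shapes, by a theorem of Bridson \cite{B}. For a general space, the structure theory of Caprace and Monod leads to the case of a closed, cocompact group that is totally disconnected but not discrete. They proved in Section 6 of \cite{CM1} that such a group has no parabolic element of translation length zero. They also proved that it has no parabolic element at all if the space is geodesically complete, by showing that the stabilizers of points are then open. This leaves open whether parabolic elements of positive translation length occur when geodesics are not extendable. Extendability is a real restriction: Monod and Py \cite{MP} constructed minimal cocompact spaces that do not have it.

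In this paper we show that such elements never occur, and we answer the question for all closed cocompact groups.

\subsection{Main theorems and examples}

For an isometry $f$ of a complete $\CAT(0)$-space $X$, put $d_f(x):=d(x,fx)$ and $|f|:=\inf_X d_f$. The number $|f|$ is the \emph{translation length}. We call $f$ \emph{semi-simple} if the infimum is attained, and \emph{parabolic} otherwise. A semi-simple isometry is \emph{elliptic} if $|f|=0$ and \emph{hyperbolic} if $|f|>0$. By the \emph{type} of $f$ we mean one of elliptic, hyperbolic, and parabolic. A parabolic isometry with $|f|=0$ is called \emph{neutral}.

All locally compact groups in this paper are second countable. An isometric action of a locally compact group $G$ on a proper $\CAT(0)$-space is called \emph{geometric} if it is continuous, proper, and cocompact. The main example is a closed, cocompact subgroup of $\Isom(X)$. Let $G^\circ$ be the identity component of $G$. The quotient of $G^\circ$ by its largest compact normal subgroup is a Lie group. We write $\mathfrak g$ for its Lie algebra, and $\Ad\colon G\to GL(\mathfrak g)$ for the continuous representation given by conjugation.

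Our first result says that every element is semi-simple modulo $G^\circ$.

\begin{thm}\label{thm:element}
Let a locally compact group $G$ act geometrically on a proper $\CAT(0)$-space, and let $g\in G$.
\begin{enumerate}
\item For every $\epsilon>0$ there is $a\in G^\circ$ with $|a|<\epsilon$ such that $ag$ is semi-simple and $|ag|=|g|$.
\item If $g$ is parabolic, then $\Ad(g)$ fixes a non-zero vector of $\mathfrak g$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:td}
Let a totally disconnected, locally compact group $G$ act geometrically on a proper $\CAT(0)$-space. Then every element of $G$ is semi-simple. Moreover, the set $\{\,|g| \mid g\in G\,\}\cap[0,R]$ is finite for every $R$.
\end{cor}

Next we characterize the groups that contain a parabolic element. A \emph{flat} is a convex subset isometric to some Euclidean space $\mathbb E^k$, where $k=0$ is allowed.

\begin{thm}\label{thm:group}
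Let a locally compact group $G$ act geometrically on a proper $\CAT(0)$-space. Then the following are equivalent.
\begin{enumerate}
\item $G$ contains a parabolic element.
\item $G^\circ$ contains a neutral parabolic element.
\item $G^\circ$ leaves no flat invariant.
\end{enumerate}
\end{thm}

If $\Isom(X)$ is cocompact and fixes no point at infinity, then all parabolic isometries come from simple Lie factors (Corollary \ref{cor:lie}). It follows that a discrete group can exclude parabolic isometries from every space on which it acts geometrically.

\begin{cor}\label{cor:simple}
Let a discrete group $\Gamma$ act geometrically on a proper $\CAT(0)$-space $X$. Assume that every finite-dimensional real representation of $\Gamma$ has finite image. Then every isometry of $X$ is semi-simple, and the translation lengths of the isometries of $X$ form a closed, discrete subset of $\mathbb R$.
\end{cor}

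Finitely generated linear groups are residually finite. Hence Corollary \ref{cor:simple} applies to every infinite simple $\CAT(0)$ group, for instance to those of Burger and Mozes \cite{BM}.

The following examples illustrate the assumptions.

\begin{exmp}\label{exmp:product}
Let $X:=\mathbb H^2\times\mathbb R$, where $\mathbb H^2$ is the upper half-plane, and let $g(z,t):=(z+1,t+1)$. Then $g$ is parabolic with $|g|=1$. The group $\langle g\rangle$ is discrete but not cocompact. The group $PSL(2,\mathbb Q)\times\mathbb Q$ contains $g$ and is totally disconnected and cocompact, but it is not closed. Thus both cocompactness and properness are needed in Corollary \ref{cor:td}.
\end{exmp}

\begin{exmp}
The maps $z\mapsto 2^nz+b$, with $n\in\mathbb Z$ and $b\in\mathbb R$, form a closed, cocompact group $G$ of isometries of $\mathbb H^2$ that fixes a point at infinity. We have $G^\circ=\mathbb R$, and $\Ad$ is multiplication by $2^n$. The parabolic elements are exactly the non-trivial elements with $n=0$. Thus condition (3) of Theorem \ref{thm:group} cannot be replaced by the non-amenability of $G^\circ$.
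\end{exmp}

\subsection{Key ideas of the proofs}

By cocompactness, suitable conjugates of any $g\in G$ converge to a semi-simple element $s$. If $G$ is discrete, the conjugates are eventually equal to $s$. If stabilizers are open, they eventually agree with $s$ at a point of minimal displacement. Neither argument is available in general, and Example \ref{exmp:product} shows that conjugates of a parabolic element may converge to a hyperbolic one.

For a totally disconnected group we make one more conjugation. It moves the difference between $s$ and a nearby element into a compact subgroup normalized by $s$. This subgroup need not be open, but its fixed point set is non-empty, convex, and $s$-invariant, and the two isometries coincide there. The algebraic step belongs to Willis' theory of tidy subgroups \cite{W}, and conjugations of this kind were used by Caprace, Reid, and Willis \cite{CRW}. We prove the version that we need in Section \ref{sec:perturb}, and then extend it to arbitrary locally compact groups.

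Theorem \ref{thm:group} is proved in Section \ref{sec:group} by induction on $\dim\mathfrak g$, starting from Corollary \ref{cor:td}. If $\mathfrak g\ne0$ and there is no neutral parabolic element, we find a normal vector subgroup whose elements have bounded displacement. They fix the whole ideal boundary. They cannot be parabolic, because the fixed point set of a parabolic isometry has radius at most $\pi/2$. The flat torus theorem then splits off a Euclidean factor.

\section{Preliminaries}

We refer to \cite{BH} for basic facts on $\CAT(0)$-spaces. Let $X$ be a complete $\CAT(0)$-space with ideal boundary $X(\infty)$, and let $f$ be an isometry of $X$. The function $d_f$ is convex and continuous. The type and the translation length are invariant under conjugation. For any $x\in X$ we have
\begin{equation}\label{eq:stable}
|f|=\lim_{n\to\infty}d(x,f^nx)/n
\end{equation}
(II.6.6 in \cite{BH}). An isometry $(f_1,f_2)$ of a product is semi-simple if and only if both $f_1$ and $f_2$ are. Every isometry of $\mathbb E^k$ is semi-simple. A compact group $C$ acting continuously by isometries on $X$ has a non-empty, closed, convex fixed point set $\Fix(C)$.

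\begin{lem}\label{lem:restrict}
Let $f$ be an isometry of a complete $\CAT(0)$-space $X$.
\begin{enumerate}
\item If $Z\subset X$ is non-empty, closed, convex, and $fZ=Z$, then $f$ and $f|_Z$ have the same type and translation length.
\item Let $C$ be a group of isometries normalized by $f$, with $\Fix(C)\ne\emptyset$. Then $cf$ and $f$ have the same type and translation length for every $c\in C$.
\end{enumerate}
\end{lem}

\begin{proof}
The nearest point projection $\pi$ to $Z$ is $1$-Lipschitz and commutes with $f$. Hence $d_f\circ\pi\le d_f$, which gives (1). For (2), the set $\Fix(C)$ is invariant under $f$ and $cf$, and the two isometries agree on it. We apply (1) to both.
\end{proof}

Recall that a continuous action of $G$ on a proper space is proper if $\{\,g \mid d(x,gx)\le R\,\}$ is compact for all $x$ and $R$. An elliptic element then generates a relatively compact subgroup. The restriction of a geometric action to a non-empty, closed, convex, invariant subset is again geometric.

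We use two classical theorems on locally compact groups (cf.~\cite{MZ}). By van Dantzig's theorem, the compact open subgroups of a totally disconnected, locally compact group form a neighborhood basis of the identity. By the Gleason--Yamabe theorem, a locally compact group $L$ with $L/L^\circ$ compact has a largest compact normal subgroup $C(L)$, and $L/C(L)$ is a Lie group. Every topological automorphism of $L$ preserves $C(L)$. The identity component of $L/C(L)$ is $L^\circ C(L)/C(L)$, so that $L^\circ C(L)$ is open in $L$.

\section{Perturbation of group elements}\label{sec:perturb}

\subsection{Totally disconnected groups}

The following is a variant of arguments in \cite{W,CRW}.

\begin{lem}\label{lem:shadow}
Let $H$ be a locally compact group, $s\in H$, and $W\subset H$ a compact open subgroup. Then there is an open subgroup $V\subset W$ such that for every $t\in Vs$ there is $r\in V$ with
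\[
r^{-1}trs^{-1}\in\bigcap_{n\in\mathbb Z}s^nWs^{-n}.
\]
\end{lem}

\begin{proof}
Put $\alpha(x):=sxs^{-1}$ and
\[
W_k:=\{\,x\in H \mid \alpha^i(x)\in W \text{ for } 0\le i\le k\,\}.
\]
This is a decreasing sequence of compact open subgroups, and $\alpha(W_{k+1})\subset W_k$. For $x\in W_{k+1}$ we have $\alpha(x)\in W_{k+1}$ if and only if $x\in W_{k+2}$. Thus $\alpha$ induces an injection of finite coset spaces
\[
W_{k+1}/W_{k+2}\longrightarrow W_k/W_{k+1}.
\]
There is $m$ such that these maps are bijective for all $k\ge m$. Set $V:=W_m$. Composing $n$ of the bijections gives $V=\alpha^n(W_{m+n})W_{m+1}$. Taking inverses, we obtain
\begin{equation}\label{eq:factor}
V=W_{m+1}\,\alpha^n(W_{m+n})\qquad\text{for all } n\ge0.
\end{equation}

Let $t=vs$ with $v\in V$. Define a homeomorphism $\Phi$ of $H$ by $\Phi(x):=txs^{-1}=v\alpha(x)$. It satisfies $\Phi^i(xy)=\Phi^i(x)\alpha^i(y)$. We claim that
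\[
F_n:=\{\,x\in H \mid \Phi^i(x)\in V \text{ for } 0\le i\le n\,\}
\]
is non-empty for every $n\ge0$. We have $F_0=V$. Let $x\in F_n$. By \eqref{eq:factor} there is $y\in W_{m+n}$ such that $z:=\Phi^n(x)\alpha^n(y)$ belongs to $W_{m+1}$. For $0\le i\le n$ we have $\alpha^i(y)\in V$, and hence $\Phi^i(xy)\in V$. Moreover, $\Phi^{n+1}(xy)=v\alpha(z)\in V$. Thus $xy\in F_{n+1}$, and the claim follows by induction.

The sets
\[
\Phi^n(F_{2n})=\{\,x\in H \mid \Phi^i(x)\in V \text{ for } |i|\le n\,\}
\]
are non-empty, compact, and decreasing. Let $r$ be a point of their intersection. Then $r\in V$, and for every $n\in\mathbb Z$,
\[
\alpha^n(r^{-1}trs^{-1})=\Phi^n(r)^{-1}\Phi^{n+1}(r)\in V\subset W.
\]
This proves the lemma.
\end{proof}

The next proposition needs neither properness nor cocompactness.

\begin{prop}\label{prop:constant}
Let a totally disconnected, locally compact group $H$ act continuously by isometries on a complete $\CAT(0)$-space. Then the type and the translation length are locally constant on $H$.
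\end{prop}

\begin{proof}
Let $s\in H$. Take a compact open subgroup $W$, and let $V$ be as in Lemma \ref{lem:shadow}. The group $C:=\bigcap_n s^nWs^{-n}$ is compact and normalized by $s$. Every element of the neighborhood $Vs$ of $s$ is conjugate to $cs$ for some $c\in C$. The proposition follows from Lemma \ref{lem:restrict}(2).
\end{proof}

\subsection{Locally compact groups}

\begin{lem}\label{lem:general}
Let $G$ be a locally compact group and let $g_i\to s$ in $G$. Then there are a closed subgroup $L\supset G^\circ$ and a sequence $r_i\to1$ in $G$ with the following properties.
\begin{enumerate}
\item $L/G^\circ$ is compact, $L^\circ=G^\circ$, and $s$ normalizes $L$.
\item The elements $u_i:=r_i^{-1}g_ir_is^{-1}$ converge to $1$, and belong to $L$ for all large $i$.
\end{enumerate}
\end{lem}

\begin{proof}
We denote by $x\mapsto\bar x$ the projection to the totally disconnected group $H:=G/G^\circ$. Let $W^1\supset W^2\supset\cdots$ be compact open subgroups forming a neighborhood basis of the identity in $H$. Let $L$ be the preimage of $K:=\bigcap_n\bar s^nW^1\bar s^{-n}$. Then (1) holds.

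Apply Lemma \ref{lem:shadow} to $\bar s$ and $W^j$, and call the resulting subgroup $V^j$. For large $i$, let $j(i)$ be the largest $j\le i$ with $\bar g_i\in V^j\bar s$. Then $j(i)\to\infty$. The lemma gives $\bar r_i\in W^{j(i)}$ with $\bar r_i^{-1}\bar g_i\bar r_i\bar s^{-1}\in K$. We have $\bar r_i\to1$. Since the projection is open and $G$ is first countable, we can choose lifts $r_i\to1$. They satisfy (2).
\end{proof}

\section{Semi-simplicity modulo the identity component}

In this section $G$ acts geometrically on a proper $\CAT(0)$-space $X$. We fix $o\in X$ and $D>0$ such that every $G$-orbit meets the closed ball $B(o,D)$.

\subsection{Limits of conjugates}

The following argument is standard (cf.~\cite{BH,CM1}).

\begin{lem}\label{lem:limit}
For every $g\in G$ there are $h_i\in G$ such that $h_igh_i^{-1}$ converges to a semi-simple element $s\in G$ with $|s|=|g|$ and $d(o,so)\le|g|+2D$.
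\end{lem}

\begin{proof}
Take $x_i\in X$ with $d_g(x_i)\to|g|$, and $h_i\in G$ with $h_ix_i\in B(o,D)$. The elements $g_i:=h_igh_i^{-1}$ satisfy $d(o,g_io)\le d_g(x_i)+2D$. By properness, we may pass to a subsequence such that $g_i\to s$ and $h_ix_i\to x$. Then $d_s(x)=|g|$. For every $y\in X$ we have $d_s(y)=\lim d_{g_i}(y)\ge|g|$. Hence $d_s$ attains its minimum $|g|$ at $x$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:element}}

Let $g_i=h_igh_i^{-1}\to s$ be as in Lemma \ref{lem:limit}, and take $L$, $r_i$, and $u_i$ as in Lemma \ref{lem:general}. With $k_i:=r_i^{-1}h_i$, we have
\begin{equation}\label{eq:normal}
k_igk_i^{-1}=u_is.
\end{equation}
The compact group $C:=C(L)$ is normalized by $s$ and by $G^\circ$.

(1): Since $G^\circ C$ is open in $L$ and $u_i\to1$, we can write $u_i=a_ic_i$ for large $i$, where $a_i\in G^\circ$ and $c_i\in C$. Fix $z\in\Fix(C)$. Then
\[
|a_i|\le d(z,a_iz)=d(z,u_iz)\longrightarrow0.
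\]
Choose $i$ with $|a_i|<\epsilon$, and put $a:=k_i^{-1}a_i^{-1}k_i\in G^\circ$. Then $|a|<\epsilon$, and \eqref{eq:normal} gives $ag=k_i^{-1}(c_is)k_i$. By Lemma \ref{lem:restrict}(2), this element is semi-simple and has translation length $|s|=|g|$.

(2): Assume that $1$ is not an eigenvalue of $\Ad(g)$. We show that $g$ is semi-simple. Since $\Ad(s)$ is a limit of conjugates of $\Ad(g)$, the two have the same characteristic polynomial. Thus $\id-\Ad(s)$ is invertible.

The group $C(G^\circ)$ is normal in $L$, so that it lies in $C$. Conversely, $G^\circ\cap C$ is a compact normal subgroup of $G^\circ$. Hence $G^\circ\cap C=C(G^\circ)$. This identifies the identity component $M$ of the Lie group $L/C$ with $G^\circ/C(G^\circ)$, compatibly with conjugation by $s$.

The smooth map $M\ni b\mapsto b\,(sb^{-1}s^{-1})\in M$ has differential $\id-\Ad(s)$ at the identity. Its image therefore contains a neighborhood of the identity in $L/C$. For large $i$, we obtain $b\in G^\circ$ and $c\in C$ with $u_i=c\,bsb^{-1}s^{-1}$. By \eqref{eq:normal},
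\[
k_igk_i^{-1}=c\,(bsb^{-1}).
\]
The element $bsb^{-1}$ is semi-simple and normalizes $C$. Lemma \ref{lem:restrict}(2) shows that $g$ is semi-simple. \qed

\subsection{Proof of Corollary \ref{cor:td}}

The first assertion is Theorem \ref{thm:element}(1) with $G^\circ=\{1\}$. By Lemma \ref{lem:limit}, every translation length in $[0,R]$ is realized in the compact set $\{\,s\in G \mid d(o,so)\le R+2D\,\}$. By Proposition \ref{prop:constant}, the translation length takes only finitely many values on this set. \qed

\section{Groups without neutral parabolic elements}\label{sec:group}

\subsection{Isometries of bounded displacement}

We use the following theorem of Geoghegan and Ontaneda.

\begin{thm}[\cite{GO}]\label{thm:go}
Let $X$ be a non-compact, proper $\CAT(0)$-space on which $\Isom(X)$ acts cocompactly. Then there is $D'>0$ such that for all $x,y\in X$ some ray from $x$ meets $B(y,D')$.
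\end{thm}

In such a space, every $\xi\in X(\infty)$ is an endpoint of a line. Indeed, let $\gamma$ be a ray tending to $\xi$, and take rays from $\gamma(i)$ that meet $B(\gamma(0),D')$. After reparametrization, a subsequence converges to a line with one endpoint $\xi$.

The fixed point set of a parabolic isometry in $X(\infty)$ has Tits radius at most $\pi/2$. This is due to Schroeder for Hadamard manifolds (Appendix 3 in \cite{BGS}), and was extended to $\CAT(0)$-spaces by Fujiwara, Nagano, and Shioya \cite{FNS} and by Caprace and Monod \cite{CM1}. The next lemma combines this estimate with Theorem \ref{thm:go}. We include the argument, following Section 3 of \cite{CM1}.

\begin{lem}\label{lem:bounded}
Let $X$ be a proper $\CAT(0)$-space on which $\Isom(X)$ acts cocompactly. If $f$ is an isometry with $d_f$ bounded, then $f$ is semi-simple.
\end{lem}

\begin{proof}
Suppose that $f$ is parabolic. The sets $B_i:=\{d_f\le|f|+1/i\}$ are non-empty, closed, convex, and decreasing, and have empty intersection. Fix $o\in X$, and let $p_i$ be its projection to $B_i$. Since $X$ is proper, we have $d(o,p_i)\to\infty$. We may assume that $p_i\to\xi\in X(\infty)$.

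Let $\sigma$ be a line with $\sigma(\infty)=\xi$. Put $\eta:=\sigma(-\infty)$, and let $b_\eta$ be a Busemann function of $\eta$. On the ray $\gamma_i$ from $p_i$ to $\eta$, the function $d_f$ is convex and bounded, hence non-increasing. So $\gamma_i$ lies in $B_i$. As the projection to $B_i$ is $1$-Lipschitz, we have $d(p_i,\gamma_i(t))\le d(o,\gamma_i(t))$ for all $t$. This gives $b_\eta(p_i)\le b_\eta(o)$.

By convexity, $b_\eta\le b_\eta(o)$ on the segments $[o,p_i]$, and therefore on the ray from $o$ to $\xi$. This ray is asymptotic to $\sigma|_{[0,\infty)}$, along which $b_\eta$ grows with unit speed. Since $b_\eta$ is $1$-Lipschitz, we have a contradiction.
\end{proof}

\subsection{Normal vector subgroups}

\begin{lem}\label{lem:split}
Let $G$ act geometrically on a proper $\CAT(0)$-space $X$. Let $A\cong\mathbb R^k$ be a closed normal subgroup that contains no neutral parabolic element. Then there is a non-empty, closed, convex, $G$-invariant subset $\mathbb E^k\times Y\subset X$ with the following properties.
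\begin{enumerate}
\item $A$ acts trivially on $Y$, and simply transitively by translations on $\mathbb E^k$.
\item $G$ preserves the splitting, and $G/A$ acts geometrically on $Y$.
\item For every $g\in G$, some element of $Ag$ has the same type and translation length on $X$ as $g$ has on $Y$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $A$ is abelian and acts continuously, \eqref{eq:stable} shows that $a\mapsto|a|$ is a seminorm on $A$. If $|a|=0$, then $a$ is elliptic by assumption. It then generates a relatively compact subgroup of $\mathbb R^k$, so that $a=1$. Thus $|\cdot|$ is a norm, and it is invariant under conjugation by $G$.

It follows that the $G$-conjugacy class of each $a\in A$ is relatively compact. Since $d_a(gx)=d_{g^{-1}ag}(x)$ and $G$ is cocompact, $d_a$ is bounded on $X$. By Lemma \ref{lem:bounded}, every element of $A$ is semi-simple.

Let $\Lambda\cong\mathbb Z^k$ be a lattice in $A$. It acts properly by semi-simple isometries. By the flat torus theorem (II.7.1 in \cite{BH}), the set
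\[
\Min(\Lambda):=\{\,x\in X \mid d_a(x)=|a| \text{ for all } a\in\Lambda\,\}
\]
is non-empty and splits as $\mathbb E^k\times Y'$. Here $\Lambda$ acts trivially on $Y'$ and as a lattice of translations on $\mathbb E^k$. The normalizer of $\Lambda$, which contains $A$, preserves this set and its splitting.

On $\mathbb E^k$, the group $A$ commutes with a lattice of translations, and so it acts by translations. The resulting continuous homomorphism $\mathbb R^k\to\mathbb R^k$ has a lattice in its image, and hence is an isomorphism. On $Y'$, the group $A$ acts through the compact group $A/\Lambda$. Let $Y\subset Y'$ be its fixed point set. Then (1) holds.

For $a\in A$ and $(e,y)\in\mathbb E^k\times Y'$, we have $d_a(e,y)^2=|a|^2+d(y,ay)^2$. Therefore
\[
\mathbb E^k\times Y=\{\,x\in X \mid d_a(x)=|a| \text{ for all } a\in A\,\}.
\]
This set is $G$-invariant because $A$ is normal. The group $G$ permutes the $A$-orbits $\mathbb E^k\times\{y\}$, and so it preserves the splitting (I.5.3 in \cite{BH}). The induced action of $G/A$ on $Y$ is continuous and cocompact.

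For $g\in G$, let $g'$ be the element of $Ag$ that fixes the origin $0\in\mathbb E^k$. Then $d_{g'}(0,y)=d(y,gy)$ for $y\in Y$. Thus the closed set $\{\,Ag \mid d(y,gy)\le R\,\}$ is contained in the image of a compact subset of $G$. This proves (2). Applying Lemma \ref{lem:restrict}(1) to $g'$ and $\{0\}\times Y$, we obtain (3).
\end{proof}

\subsection{Proof of Theorem \ref{thm:group}}

The implication (2) $\Rightarrow$ (1) is clear. If $G^\circ$ leaves a flat invariant, then all its elements are semi-simple by Lemma \ref{lem:restrict}(1). This gives (2) $\Rightarrow$ (3). It remains to prove the following statement.
\begin{itemize}
\item[($*$)] If $G^\circ$ contains no neutral parabolic element, then every element of $G$ is semi-simple, and $G^\circ$ leaves a flat invariant.
\end{itemize}

We use induction on $\dim\mathfrak g$. The compact group $C:=C(G^\circ)$ is normal in $G$. The quotient $G/C$ acts geometrically on $\Fix(C)$ and has identity component $G^\circ/C$. By Lemma \ref{lem:restrict}(1), it suffices to prove ($*$) for this action. We may therefore assume that $G^\circ$ is a Lie group without non-trivial compact normal subgroups.

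If $G^\circ$ is trivial, then ($*$) follows from Corollary \ref{cor:td}. From now on, let $G^\circ$ be non-trivial.

We first show that $\mathfrak g$ is not semi-simple. Suppose that it is. Since $G^\circ$ is non-compact, Weyl's theorem shows that $\mathfrak g$ is not of compact type. The restricted root decomposition then gives $T,Z\in\mathfrak g$ such that $[T,Z]=Z$ and $\ad Z$ is non-zero and nilpotent. The element $u:=\exp Z$ is conjugate to $\exp(e^{-t}Z)$, which tends to $1$ as $t\to\infty$. Hence $|u|=0$. The sequence $\Ad(u^n)$ is unbounded, and so $u$ is not elliptic. Thus $u$ is a neutral parabolic element, contrary to the assumption.

The solvable radical of $G^\circ$ is therefore non-trivial. Let $A$ be the closure of the last non-trivial term of its derived series. This is a closed, connected, abelian subgroup preserved by all topological automorphisms of $G^\circ$. In particular, it is normal in $G$. Its maximal torus is a compact normal subgroup of $G^\circ$, and hence is trivial. So $A\cong\mathbb R^k$ with $k\ge1$.

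Let $\mathbb E^k\times Y$ be the subset given by Lemma \ref{lem:split}. The group $G/A$ acts geometrically on $Y$. Its identity component $G^\circ/A$ has dimension $\dim\mathfrak g-k$, and contains no neutral parabolic element by Lemma \ref{lem:split}(3). By the induction hypothesis, every element of $G$ is semi-simple on $Y$, and $G^\circ$ leaves a flat $F\subset Y$ invariant.

Consequently, every element of $G$ is semi-simple on $\mathbb E^k\times Y$, and hence on the whole space. The flat $\mathbb E^k\times F$ is invariant under $G^\circ$. This proves ($*$) and Theorem \ref{thm:group}. \qed

\section{Spaces without fixed points at infinity}

We combine Corollary \ref{cor:td} with two results of Caprace and Monod. An action is called \emph{minimal} if the whole space is the only non-empty, closed, convex, invariant subset.

\begin{thm}[\cite{CM1,CM2}]\label{thm:cm}
Let $X$ be a proper $\CAT(0)$-space on which $\Isom(X)$ acts cocompactly.
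\begin{enumerate}
\item Assume that $\Isom(X)$ fixes no point of $X(\infty)$. Then it leaves invariant a non-empty, closed, convex subset
\[
X'=X_1\times\dots\times X_p\times\mathbb E^n\times Y,\qquad p,n\ge0,
\]
such that $\Isom(X')$ has an open subgroup of finite index
\[
G^*=S_1\times\dots\times S_p\times\Isom(\mathbb E^n)\times H
\]
acting componentwise. Each $S_i$ is a connected, non-compact, simple Lie group with trivial center, and $H$ is totally disconnected.
\item Assume that $\Isom(X)$ is unimodular and acts minimally. Then its fixed points in $X(\infty)$ lie in the boundary of the maximal Euclidean factor of $X$.
\end{enumerate}
\end{thm}

Part (1) is contained in Theorem 1.6 and Addendum 1.8 of \cite{CM1}. Their hypothesis that the Tits boundary has finite dimension holds by Theorem C of \cite{K}. Part (2) is contained in Theorem M of \cite{CM2}.

\begin{cor}\label{cor:lie}
In the situation of Theorem \ref{thm:cm}(1), an element of $G^*$ is parabolic if and only if, for some $i$, its component in $S_i$ is parabolic on $X_i$. Moreover, $X$ admits a parabolic isometry only if $p\ge1$.
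\end{cor}

\begin{proof}
The group $G^*$ acts geometrically on $X'$, and so $H$ acts geometrically on $Y$. By Corollary \ref{cor:td}, the component in $H$ is always semi-simple. So is the Euclidean component, and the first assertion follows.

If $p=0$, then $\Isom(X')^\circ$ leaves the flats $\mathbb E^n\times\{y\}$ invariant. By Theorem \ref{thm:group}, $X'$ has no parabolic isometry. By Lemma \ref{lem:restrict}(1), neither does $X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:simple}]
All non-empty, closed, convex, $\Isom(X)$-invariant subsets meet a fixed compact ball. By Zorn's lemma, there is a minimal one. In view of Lemma \ref{lem:restrict}(1), we may replace $X$ by it. Thus we assume that $\Isom(X)$ acts minimally.

The image of $\Gamma$ is a lattice in $\Isom(X)$, which is therefore unimodular. A point reflection of the Euclidean factor of $X$ fixes no point in the boundary of that factor. Hence $\Isom(X)$ fixes no point of $X(\infty)$, by Theorem \ref{thm:cm}(2). So Theorem \ref{thm:cm}(1) applies, with $X'=X$.

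Let $\Gamma^*\subset\Gamma$ be the preimage of $G^*$. It has finite index, and its image in $G^*$ is cocompact. Its projection to each non-compact factor of $G^*$ is thus infinite. The groups $S_i$ and $\Isom(\mathbb E^n)$ are linear. If $p\ge1$ or $n\ge1$, then inducing from $\Gamma^*$ to $\Gamma$ gives a finite-dimensional real representation of $\Gamma$ with infinite image. Therefore $p=n=0$, and $\Isom(X)$ is totally disconnected. The assertion now follows from Corollary \ref{cor:td}.
\end{proof}

\end{document}
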